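\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\epsilon}
\newcommand{\F}{\mathcal{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\Branch}{\textsc{Branch}}

\title{A Simple Tester for Outerplanarity (and All Forbidden Minors)\\ With One-Sided Error}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a short proof that, in $n$-vertex graphs of bounded degree, $\F$-minor freeness
can be tested with one-sided error using $\tilde O(\sqrt n/\eps^5)$ queries, for every
finite family $\F$. If $\F$ contains a planar graph, the same bound holds for the running
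time. This contains the $\tilde O(n^{2/3}/\eps^5)$ theorem of Fichtenberger, Levi, Vasudev
and W\"otzel, which covers outerplanar graphs and cactus graphs. It also replaces the
factor $n^{o(1)}$ in the bound of Kumar, Seshadhri and Stolman by a polylogarithm, as
conjectured by Benjamini, Schramm and Shapira. The tester runs random walks and looks for
a forbidden minor in what it has seen. The analysis applies one entropy inequality twice:
either the walks spread out and their collisions form a clique minor, or they stay
concentrated and their endpoints split the graph into small pieces that can be read in full.
\end{abstract}

\section{Introduction}

Planar graphs, outerplanar graphs and, by the theorem of Robertson and
Seymour~\cite{RS04}, all other minor-closed classes are described by finitely many
forbidden minors. Property testing asks how much of a graph one must read to tell the
members of such a class from graphs that are far from it. We work in the bounded degree
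model of Goldreich and Ron~\cite{GR02}, where the graph is accessed through its adjacency
lists. A tester with \emph{one-sided error} may never reject a member of the class, so its
task amounts to finding a forbidden minor.

Benjamini, Schramm and Shapira~\cite{BSS08} conjectured that $\tilde O(\sqrt n)$ queries
suffice for every fixed minor $H$. Czumaj et al.~\cite{CGRSSS14} confirmed this for cycles,
and proved a lower bound of $\Omega(\sqrt n)$ whenever $H$ is not a forest. Fichtenberger,
Levi, Vasudev and W\"otzel~\cite{FLVW18} obtained a sublinear bound for three further
families of minors, and Kumar, Seshadhri and Stolman~\cite{KSS18} reached $n^{1/2+o(1)}$
for all $H$. Both of these proofs are intricate. The purpose of this paper is to give a
simple proof of the theorem of~\cite{FLVW18}. The argument makes no use of the shape of the
minor, and it yields the conjectured bound.

\subsection{Our results}

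A graph is \emph{$\F$-minor free} if no member of $\F$ is a minor of it. The members of
$\F$ need not be connected, and implied constants depend only on $\F$. We prove the
following (Theorem~\ref{thm:general} gives explicit bounds).

\begin{theorem}\label{thm:main}
For every finite family $\F$ and every $\eps>0$, there is a one-sided $\eps$-tester for
$\F$-minor freeness of $n$-vertex graphs of degree at most $\Delta$ that makes
$\tilde O(\Delta\sqrt n/\eps^5)$ queries. If $\F$ contains a planar graph, its running time
is also $\tilde O(\Delta\sqrt n/\eps^5)$.
\end{theorem}

The graph $K_{2,k}$, the $(k\times2)$-grid and the $k$-circus (a $k$-vertex path whose
vertices are joined to one apex by paths of length two) are planar, and so are their
minors. Hence we recover the main theorem of~\cite{FLVW18}, with a smaller exponent.

\begin{corollary}\label{cor:flvw}
If $\F$ contains a minor of $K_{2,k}$, of the $k$-circus or of the $(k\times2)$-grid, then
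$\F$-minor freeness of bounded degree graphs has a one-sided $\eps$-tester with query
complexity and running time $\tilde O(\sqrt n/\eps^5)$. In particular, this holds for
outerplanarity and for being a cactus graph.
\end{corollary}

The technical version of that theorem in~\cite{FLVW18} gives
$\tilde O(n^{2/3}f^3/\eps^5)$ queries under a separability hypothesis with a parameter $f$,
and the same running time if $\F$ contains a planar graph. Theorem~\ref{thm:main} contains
this version too, and needs no such hypothesis.

\subsection{Related Work}

The tester of~\cite{FLVW18} partitions the graph into Voronoi cells, core clusters, super
clusters and remote clusters. Its analysis shows that large cuts force each of the three
minors, and implements the partitions locally. We use none of these ingredients.

The closest work is that of Kumar, Seshadhri and Stolman~\cite{KSS18}. The form of our
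tester is theirs, and so is the division into a case where walks leak and a case where they
are trapped. They in turn build on the bipartiteness tester of Goldreich and
Ron~\cite{GR99} and on the construction of minors in expanders by Kleinberg and
Rubinfeld~\cite{KR96}. Their analysis stratifies the vertices by the norms of returning
walks in the leaking case. In the trapped case it peels off pieces using projected Markov
chains and the Lov\'asz--Simonovits curve. Our contribution is an analysis that needs none
of these steps.

Fei and Rubinfeld~\cite{FR26} recently removed the peeling from the analysis
of~\cite{GR99}, by combining the walk distributions of all start vertices into a solution
of a semidefinite program. Our treatment of the trapped case has a similar spirit. With
two-sided error, the number of queries need not depend on $n$~\cite{BSS08,HKNO09} and can
be polynomial in $\Delta/\eps$~\cite{KSS19}.

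\subsection{Challenges and Techniques}

The main difficulty is that random walks in an arbitrary graph need not mix, so there is no
evident reason for two of them to collide. A weaker statement, however, holds in
\emph{every} graph. The entropy of a walk never exceeds $\ln n$, so a late step adds little
to it. This forces a long walk to forget its beginning: two typical vertices that are $s$
steps apart have nearly the same distribution after $t\gg s\ln n$ steps.

Now run $s$ steps from a random vertex $x$, and ask whether the endpoint is one of the few
vertices that are likely to be reached from $x$.
\begin{itemize}
\item Suppose that often it is not. Then several such endpoints are scattered, so given
$t$-step walks from them rarely meet. Yet these walks have nearly the same distribution, so
among $O(\sqrt n)$ of them some do end at the same vertex. One collision for each pair of
endpoints gives a clique minor (Section~\ref{sec:minor}).
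\item Suppose that it almost always is. Label every vertex by the endpoint of its $s$-step
walk. Neighbors have nearly the same distribution, so the labels can be drawn to agree
along most edges. The label classes are then, up to few vertices, small pieces that walks
uncover completely (Section~\ref{sec:partition}).
\end{itemize}

The tools are known. The entropy inequality is a finite form of one used by Benjamini,
Duminil-Copin, Kozma and Yadin~\cite{BDKY15} to study harmonic functions, and goes back to
Avez, Kaimanovich--Vershik and Erschler--Karlsson (see~\cite{BDKY15}). The labels are drawn
by correlated sampling~\cite{Bro97,KT02,Hol07}. Cutting a distribution into equal grains,
as in Lemma~\ref{lem:collision}, is a device from distribution testing~\cite{DK16,Gol16}.
We prove each of these in the form needed. The query bound relies on nothing beyond
textbook facts about entropy and probability. For the running time we also cite algorithms
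for exact minor testing.

\section{Preliminaries}\label{sec:prel}

The input is a simple graph $G=(V,E)$ with $V=[n]$, $n\ge2$, and degrees at most $\Delta$.
A query $(v,i)$ returns the $i$th neighbor of $v$, or reports that there is none. For
$0<\eps\le1$, the graph is \emph{$\eps$-far} from a property if it cannot be given the
property by changing fewer than $\eps\Delta n$ edges.

\begin{definition}
A \emph{one-sided $\eps$-tester} for a property always accepts graphs that have it, and
rejects graphs that are $\eps$-far from it with probability at least $2/3$.
\end{definition}

Recall that $H$ is a \emph{minor} of $G$ if $G$ has disjoint connected vertex sets, one for
each vertex of $H$, such that adjacent vertices of $H$ receive sets joined by an edge.

A step of a \emph{walk} at $v$ picks $i\in[2\Delta]$ uniformly, moves to the $i$th neighbor
of $v$ if it exists, and otherwise stays at $v$. The transition matrix $M$ is symmetric,
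with $M(u,v)=1/(2\Delta)$ on edges and $M(u,u)\ge1/2$. We write $p_u^j=M^j(u,\cdot)$ for
the distribution of the endpoint of a $j$-step walk from $u$.

\begin{lemma}[cf.~\cite{BDKY15}]\label{lem:entropy}
Let $P$ be a symmetric stochastic $n\times n$ matrix and $\ell\ge1$. If $x$ is uniform and
$v$ is drawn from $P(x,\cdot)$, then
\[
\E\,\bigl\|P^{\ell}(v,\cdot)-P^{\ell+1}(x,\cdot)\bigr\|_1^2\le\frac{2\ln n}{\ell}.
\]
\end{lemma}
\begin{proof}
Let $X_0=x,X_1=v,X_2,\dots$ be the Markov chain with matrix $P$. It is stationary. Let
$h_j=\Ent(X_j\mid X_0)$ be the conditional Shannon entropy, so $0\le h_j\le\ln n$. By the
Markov property and stationarity, the conditional mutual information satisfies
\[
I_j:=I(X_1;X_{j+1}\mid X_0)=\Ent(X_{j+1}\mid X_0)-\Ent(X_{j+1}\mid X_1)=h_{j+1}-h_j .
\]
The data processing inequality gives $I_1\ge I_2\ge\cdots$, so
$\ell I_\ell\le h_{\ell+1}-h_1\le\ln n$. Finally, $I_\ell$ is the expected
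Kullback--Leibler divergence $\mathrm{KL}\bigl(P^\ell(v,\cdot)\,\|\,P^{\ell+1}(x,\cdot)\bigr)$,
and Pinsker's inequality states that $\|p-q\|_1^2\le2\,\mathrm{KL}(p\,\|\,q)$.
\end{proof}

\paragraph{Parameters.}
Let $r\ge3$ bound the number of vertices of every graph in $\F$, and put
\[
\delta=\frac{\eps}{|\F|},\qquad
s=\Bigl\lceil\frac{32\ln n}{\delta^2}\Bigr\rceil,\qquad
\ell=\Bigl\lceil\frac{64\ln n}{\delta}\Bigr\rceil,\qquad
t=\ell s,\qquad
\eta=\frac{\delta}{2^{10}r^4(t+1)^2}.
\]

\begin{definition}
The \emph{heavy set} of a vertex $x$ is $S(x)=\{v: p_x^s(v)\ge\eta\}$. The \emph{leakage}
of $G$ is $\lambda=\Pr[v\notin S(x)]$, where $x$ is uniform and $v$ is drawn from $p_x^s$.
\end{definition}

Note that $|S(x)|\le1/\eta$, and that $v\in S(x)$ if and only if $x\in S(v)$.

\section{Collisions and Evidence for Minors}\label{sec:minor}

This section shows that large leakage leads to a $K_r$-minor. We begin with a birthday
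paradox in which the two colliding walks still resemble random walks. The rule that selects
them is used only in the analysis.

\begin{lemma}\label{lem:collision}
Suppose that $\|p_u^t-p_v^t\|_1\le1$. Take an infinite sequence of $t$-step walks from $u$
and another from $v$, all independent. There is a randomized rule that selects one walk
from each sequence such that:
\begin{enumerate}
\item[(i)] the two selected walks end at the same vertex;
\item[(ii)] the sum of their positions in the sequences has expectation at most $16\sqrt n$;
\item[(iii)] each selected walk follows any given trajectory with at most $4$ times the
probability that an ordinary $t$-step walk from the same vertex does.
\end{enumerate}
\end{lemma}
\begin{proof}
For each vertex $y$, create $\lfloor4n\min\{p_u^t(y),p_v^t(y)\}\rfloor$ \emph{tickets}
belonging to $y$. The minima sum to $1-\frac12\|p_u^t-p_v^t\|_1\ge\frac12$, so the total
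number of tickets is $b\ge2n-n=n$. Independently give every walk at most one ticket: a walk
from $w\in\{u,v\}$ that ends at $y$ receives each ticket of $y$ with probability
$1/(4n\,p_w^t(y))$. Overall, every walk holds any given ticket with probability exactly
$1/(4n)$.

Scan the first sequence until $\lceil\sqrt n/2\rceil$ different tickets have appeared. Then
scan the second until one of these tickets, $\tau$, appears. Select the first holder of
$\tau$ in each sequence. This gives (i).

During the first scan at least $n/2$ tickets are unseen, so each walk shows a new one with
probability at least $1/8$. Its expected length is therefore at most
$8\lceil\sqrt n/2\rceil\le8\sqrt n$. Each walk ends the second scan with probability at
least $1/(8\sqrt n)$. This gives (ii).

The rule looks only at tickets and treats them symmetrically, so $\tau$ is uniform. Given
the tickets of all walks, a selected walk is distributed as an ordinary walk $W$
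conditioned on holding $\tau$. It thus follows a trajectory $\omega$ with probability
\[
\sum_\tau\frac1b\cdot4n\Pr[W=\omega\text{ and $W$ holds }\tau]\le4\Pr[W=\omega].\qedhere
\]
\end{proof}

Let $m=\lceil128r/\delta\rceil$ and $N=\lceil64r^2\sqrt n\rceil$. The procedure
$\Branch(x)$ runs $m$ walks of $s$ steps from $x$. From the endpoint of each, it runs $r$
batches of $N$ walks of $t$ steps.

\begin{lemma}\label{lem:minor}
If $\lambda\ge\delta/4$ and $x$ is uniform, then with probability at least $\delta/32$ the
edges traversed by $\Branch(x)$ contain a $K_r$-minor.
\end{lemma}
\begin{proof}
Call $v$ a \emph{seed} for $x$ if $v\notin S(x)$ and $\|p_v^t-p_x^{t+s}\|_1\le1/2$. Draw
$v$ from $p_x^s$. By Lemma~\ref{lem:entropy} with $P=M^s$ and Markov's inequality, the
second condition fails with probability at most $8\ln n/\ell\le\delta/8$. So $v$ is a seed
with probability at least $\delta/8$. Hence, for at least a $\delta/16$ fraction of the
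vertices $x$, the seeds have mass at least $\delta/16$ under $p_x^s$. We fix such an $x$
and show that $\Branch(x)$ succeeds with probability at least $1/2$.

\emph{Selecting the walks.} Imagine that the list of $s$-step walks and all batches are
continued forever. Let $v_1,\dots,v_r$ be the endpoints of the first $r$ walks from $x$
that end in seeds. They are independent, and since seeds lie outside $S(x)$, their common
law $\mu$ satisfies $\|\mu\|_\infty\le16\eta/\delta$. Any two seeds meet the hypothesis of
Lemma~\ref{lem:collision}. Independently for each $i<j$, apply that lemma to batch $j$ of
$v_i$ and batch $i$ of $v_j$. This selects a walk $W_{ij}$ from $v_i$ and a walk $W_{ji}$
from $v_j$ with a common endpoint.

The expected number of walks needed to obtain the $r$ seeds is at most $16r/\delta\le m/8$.
By (ii), the positions of all the selected walks have expected sum at most
$8r^2\sqrt n\le N/8$. By Markov's inequality, with probability at least $3/4$ all the
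$W_{ij}$ are actually run by $\Branch(x)$.

\emph{Disjointness.} Consider the event that
\begin{equation}\label{eq:disjoint}
W_{ij}\text{ and }W_{i'j'}\text{ share no vertex whenever }i\ne i'\text{ and }
\{i,j\}\ne\{i',j'\}.
\end{equation}
Given the seeds, two such walks are independent. By (iii), they meet with at most $16$
times the probability that independent ordinary walks from $v_i$ and $v_{i'}$ do. After
averaging over the seeds, these are two independent walks started from $\mu$. The columns
of $M$ sum to $1$, so $\|\mu M^a\|_\infty\le16\eta/\delta$ for all $a\ge0$. Summing over
the $(t+1)^2$ pairs of times, we see that $W_{ij}$ meets $W_{i'j'}$ with probability at most
\[
16\,(t+1)^2\cdot\frac{16\eta}{\delta}=\frac1{4r^4}.
\]
There are at most $r^4/2$ pairs of walks, so \eqref{eq:disjoint} fails with probability at
most $1/8$.

\emph{The minor.} With probability at least $5/8$, all the $W_{ij}$ are run and
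\eqref{eq:disjoint} holds. Let $i<j$. The walk $W_{ji}$ avoids $v_i$, because $v_i$ lies on
$W_{ik}$ for any third index $k$. We may therefore stop $W_{ij}$ just before it first
enters $W_{ji}$. After doing so for all $i<j$, the $r$ vertex sets $\bigcup_{j\ne i}W_{ij}$
are disjoint. The $i$th set is connected through $v_i$, and any two sets are joined by a
traversed edge.
\end{proof}

\section{The Underlying Partition}\label{sec:partition}

We now turn to small leakage. The partition of this section appears only in the analysis,
and the tester never computes it.

\begin{lemma}\label{lem:labels}
There is a random labeling $c:V\to V$ such that each $c(u)$ has law $p_u^s$, and the
expected number of edges $\{u,v\}$ with $c(u)\ne c(v)$ is at most $\delta\Delta n/4$.
\end{lemma}
\begin{proof}
Draw one infinite sequence of independent uniform points $(x,\theta)\in V\times[0,1]$. Let
$c(u)$ be the vertex $x$ of the first point with $\theta<p_u^s(x)$. Then $c(u)$ has law
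$p_u^s$. Two vertices $u,v$ get the same label if the first point that suits one of them
suits both. So
\[
\Pr[c(u)\ne c(v)]\le\frac{\sum_x|p_u^s(x)-p_v^s(x)|}{\sum_x\max\{p_u^s(x),p_v^s(x)\}}
\le\|p_u^s-p_v^s\|_1\le D(u,u)+D(u,v),
\]
where $D(u,v)=\|p_v^s-p_u^{s+1}\|_1$. Sum this over both orientations of every edge, and
recall that $M(u,u)\ge1/2$ and that $M(u,v)=1/(2\Delta)$ on edges. The expected number of
edges with different labels is then at most
\[
\Delta\sum_{u,v\in V}M(u,v)D(u,v)\le\Delta n\sqrt{2\ln n/s}\le\delta\Delta n/4,
\]
by Lemma~\ref{lem:entropy} with $P=M$ and the Cauchy--Schwarz inequality.
\end{proof}

It follows that many heavy sets contain minors. The set $Z$ below serves only to handle
disconnected $H$. For connected $H$ one may take $J=H$ and $Z=\emptyset$.

\begin{lemma}\label{lem:heavy}
Suppose that $\lambda<\delta/4$ and that $G$ cannot be made $H$-minor free by deleting
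fewer than $\delta\Delta n$ edges. Let $J$ be a component of $H$, and let $Z\subseteq V$
with $|Z|\le\delta n/4$. Then the set
\[
B=\{x: J\text{ is a minor of }G[S(x)\setminus Z]\}
\]
has at least $\delta n/4$ elements.
\end{lemma}
\begin{proof}
Assume that $|B|<\delta n/4$, and take the labeling of Lemma~\ref{lem:labels}.
\emph{Discard} a vertex $u$ if $u\in Z$, or $u\notin S(c(u))$, or $c(u)\in B$. Since $M^s$
is symmetric, the expected number of discarded vertices is at most
$|Z|+\lambda n+|B|<3\delta n/4$. If $J$ is a single vertex, then every vertex is discarded,
which is a contradiction. So $J$ has an edge.

Delete all edges at discarded vertices and all edges whose ends have different labels. In
expectation, and hence for some labeling, this removes fewer than $\delta\Delta n$ edges.
Every remaining component with an edge carries a single label $x\notin B$ and lies in
$S(x)\setminus Z$, so it has no $J$-minor. As $J$ is connected, the remaining graph is
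$J$-minor free, and therefore $H$-minor free. This contradicts the hypothesis.
\end{proof}

\section{The Algorithm}\label{sec:alg}

Theorem~\ref{thm:main} is a consequence of the following statement.

\begin{theorem}\label{thm:general}
For every finite family $\F$, Algorithm~\ref{alg:main} is a one-sided $\eps$-tester for
$\F$-minor freeness that makes at most $q=O(\Delta\sqrt n\log^3n/\eps^5)$ queries. Its
running time is $\tilde O(q)$ if $\F$ contains a planar graph, and $q^{1+o(1)}$ in general.
\end{theorem}

\begin{algorithm}[ht]
\caption{Testing $\F$-minor freeness}\label{alg:main}
Let $R=\lceil96r/\delta\rceil$ and $L=\lceil\ln(2n)/\eta\rceil$.
\begin{enumerate}
\item If $n\le RLs$, read all of $G$ and go to Step 3.
\item Perform $R$ independent rounds. In each, pick a uniform vertex $x$ and:
\begin{enumerate}
\item run $L$ walks of $s$ steps from $x$, and read the adjacency lists of their endpoints;
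\item run $\Branch(x)$.
\end{enumerate}
\item Let $G'$ consist of all vertices and edges seen. Accept if $G'$ is $\F$-minor free,
and reject otherwise.
\end{enumerate}
\end{algorithm}

\subsection{Efficient Implementation}

We have $s=O(\eps^{-2}\log n)$, $t=O(\eps^{-3}\log^2n)$ and $L=O(\eps^{-7}\log^5n)$, so
$RLs=O(\eps^{-10}\log^6n)$. If $n\le RLs$, then Step~1 makes $\Delta n$ queries. Otherwise
Step~2(a) makes at most $RL(s+\Delta)\le2\Delta RLs$ queries. In both cases this is at most
\[
2\Delta\min\{n,RLs\}\le2\Delta\sqrt{n\cdot RLs}=O(\Delta\sqrt n\log^3n/\eps^5).
\]
Step~2(b) takes $Rm(s+rNt)=O(\sqrt n\log^2n/\eps^5)$ walk steps in total, with at most one
query each. This proves the query bound.

The graph $G'$ has size $O(q)$ and is built in time $\tilde O(q)$. For Step~3 we use the
theorem of Bodlaender~\cite{Bod96} that every minor-closed class excluding some planar
graph can be recognized in linear time. If $\F$ has no planar member, we use instead the
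theorem of Korhonen, Pilipczuk and Stamoulis~\cite{KPS24} that a fixed minor can be
detected in a graph of size $q$ in time $q^{1+o(1)}$.

\subsection{Correctness}

Since $G'$ is a subgraph of $G$, the algorithm accepts every $\F$-minor free graph. The
next lemma therefore completes the proof of Theorem~\ref{thm:general}.

\begin{lemma}
If $G$ is $\eps$-far from being $\F$-minor free, then Algorithm~\ref{alg:main} rejects with
probability at least $2/3$.
\end{lemma}
\begin{proof}
If $n\le RLs$, then $G'=G$ and we are done. So assume that $n>RLs$, which implies
$r/\eta\le\delta n/4$. For some $H\in\F$, the graph $G$ cannot be made $H$-minor free by
deleting fewer than $\delta\Delta n$ edges, since otherwise fewer than $\eps\Delta n$
deletions would destroy all of $\F$. Imagine that the rounds go on forever, and let $T$ be
the number of rounds until the graph seen has an $H$-minor. By Markov's inequality it
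suffices to show that $\E T\le32r/\delta$.

If $\lambda\ge\delta/4$, then by Lemma~\ref{lem:minor} each round finds a $K_r$-minor, and
with it an $H$-minor, with probability at least $\delta/32$. So $\E T\le32/\delta$.

If $\lambda<\delta/4$, we collect the components of $H$ one at a time, each inside one
heavy set. Let $J$ be the next component, and let $Z$ be the union of the heavy sets used
for the earlier ones. Then $|Z|\le r/\eta\le\delta n/4$. By Lemma~\ref{lem:heavy}, with
probability at least $\delta/4$ a round picks an $x$ for which $G[S(x)\setminus Z]$ has a
$J$-minor. Step~2(a) then reads all of $G[S(x)]$, except with probability at most
$n(1-\eta)^L\le1/2$. Thus each round finds, with probability at least $\delta/8$, a
$J$-minor that is disjoint from the minors collected before. As $H$ has at most $r$
components, $\E T\le8r/\delta$.
\end{proof}

\end{document}
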